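\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{recol}[thm]{Recollection}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dT}{\breve T}
\newcommand{\dN}{\breve N}
\newcommand{\dL}{\breve\Lambda}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\holim}{holim}
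\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Recognizing $p$-compact groups by their mod $p$ cohomology, for $p$ odd}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Connected $p$-compact groups are classified by their $p$-adic root data. For $p$ odd we strengthen the uniqueness part of this classification, so that it applies to arbitrary $p$-complete spaces and asks only for their mod $p$ cohomology as an algebra over the Steenrod algebra. We prove that a $p$-complete space with the cohomology of $BX$, for a connected $p$-compact group $X$, is the classifying space of a $p$-compact group locally isomorphic to $X$. It is $BX$ itself if $X$ is simply connected, or center-free, or has no simple factor of type $A_{n-1}$ with $p^2\mid n$. This proves Notbohm's cohomological uniqueness conjecture for these groups. We also show that the conjecture fails for some simple Lie groups at every prime, and for $p$ odd we find all the simple counterexamples.
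\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

How much must one know about a space in order to identify it as the classifying space of a compact Lie group? At a prime $p$ the natural setting for this question is the theory of Dwyer and Wilkerson \cite{DW94}. A \emph{$p$-compact group} is a loop space $X=\Omega BX$ such that $BX$ is connected and $p$-complete and $H^*(X;\F_p)$ is finite. It has a maximal torus $T$ and a Weyl group $W_X$, and if $X$ is connected then $W_X$ acts on $L_X=\pi_1(T)$ as a finite $\Z_p$-reflection group. Andersen, Grodal, M{\o}ller and Viruel \cite{AGMV} proved that for $p$ odd the pair $(W_X,L_X)$ classifies connected $p$-compact groups. Andersen--Grodal \cite{AG} and M{\o}ller \cite{Mo} extended the classification to $p=2$, where root data replace reflection groups.

These theorems compare $BX$ with a space whose loop space is already known to be $\F_p$-finite, and whose Weyl group is known over $\Z_p$. The goal of this paper is to remove both assumptions for $p$ odd. We say that $Y$ \emph{has the cohomology of} $BX$ if $H^*(Y;\F_p)\cong H^*(BX;\F_p)$ as unstable algebras over the Steenrod algebra. No map between the spaces is assumed. Our main theorem is the following.

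\begin{thm}\label{main}
Let $p$ be odd, let $X$ be a connected $p$-compact group, and let $Y$ be a $p$-complete space with the cohomology of $BX$. Then $Y\simeq BX'$ for a connected $p$-compact group $X'$. Moreover
\[
(W_{X'},L_{X'}/p)\cong(W_X,L_X/p)\quad\text{and}\quad (W_{X'},L_{X'}\otimes\Q)\cong(W_X,L_X\otimes\Q).
\]
In particular there are only finitely many such $Y$ up to homotopy.
\end{thm}

For most $X$ this leaves a single possibility.

\begin{thm}[Cohomological uniqueness, $p$ odd]\label{unique}
In Theorem~\ref{main} we have $Y\simeq BX$ in each of the following cases:
\begin{enumerate}
\item $X$ is simply connected.
\item $X$ is center-free.
\item $W_X$ has no irreducible factor of type $A_{n-1}$ with $p^2\mid n$.
\end{enumerate}
\end{thm}

That $BG$ should be determined by its cohomology, for every compact connected Lie group $G$, is Conjecture~4.4 in Notbohm's survey \cite{No95}; see also \cite[\S1]{VV}. Dwyer--Miller--Wilkerson \cite{DMW} proved it for $p\nmid|W|$. Notbohm \cite{No94,No99}, and Andersen--Grodal \cite[Thm.~1.5]{AG} for $p=2$, proved uniqueness when the cohomology is polynomial on generators of degree at least $3$. For groups with odd torsion the cases known to us are $\PU(3)$, by Broto--Viruel \cite{BV}, $F_4$ at $p=3$, by Viruel \cite{Vi}, and $\PU(p)$, by Vavpeti\v c--Viruel \cite{VV}. Theorem~\ref{unique} covers all forms of the exceptional groups and all $\PU(n)$. Its proof requires no computation of their cohomology rings.

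Some restriction on $X$ is necessary: $S^1\times\SU(p^2)$ and $(S^1\times \SU(p^2))/C_p$ have classifying spaces with the same cohomology \cite[\S1]{AG}. We show that this also happens for simple groups.

\begin{thm}\label{counter}
Let $p$ be any prime and let $p^e$ be the largest power of $p$ dividing $n$. The classifying spaces of the groups $\SU(n)/C_{p^j}$, $2\le j\le e-2$, all have the same cohomology, and their $p$-completions are pairwise inequivalent.
\end{thm}

For $p$ odd these are the only exceptions among simple groups. Here $X$ is called \emph{simple} if $L_X\otimes\Q$ is irreducible.

\begin{thm}\label{simple}
Let $p$ be odd and let $X$ be a connected simple $p$-compact group. If $X$ is the $p$-completion of one of the groups in Theorem~\ref{counter}, then the $p$-complete spaces with the cohomology of $BX$ are exactly the $e-3$ spaces listed there. Otherwise $BX$ is the only one.
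\end{thm}

We use the classification of \cite{AGMV} and do not reprove it. As in \cite{DMW,No94}, Lannes theory gives a candidate maximal torus normalizer in $Y$, and we argue by induction on centralizers. The difficulty is that the induction of \cite{AGMV} divides out centers. This brings in centralizers of elements of order $p^2$, which Lannes' functor does not compute from $H^*Y$. We therefore build a map from the classifying space of a Lie group using only those elements of the quotient that lift to elements of order $p$. The method is adapted from \cite[\S\S2--3]{AGMV} and \cite{AG}. The resulting map is an equivalence away from the center, and the main new ingredient is a Comparison Theorem showing that it is an equivalence. That theorem plays a property of $H^*K(\Z/p,2)$ against Symonds' regularity theorem \cite{Sy}. Regularity was used earlier by Kuhn \cite{Ku} to bound cohomology supported on the center.

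\subsection*{The prime $2$}
We leave Theorem~\ref{main} open for $p=2$, and with it the conjecture for simply connected groups at that prime. The elements of order $2$ in a maximal torus need not have the torus as their centralizer. Step~3 in the proof of the Comparison Theorem also fails: $H^*B\mathrm{SO}(3)$ is a Noetherian quotient of $H^*K(\Z/2,2)$ which is not finite over $\F_2[w_2]$.

\subsection*{Organization of the paper}
Section~\ref{skeleton} gives the inductive proof of Theorem~\ref{main}, referring forward for its ingredients. The Comparison Theorem is proved in Section~\ref{compsection} and the Extension Theorem in Section~\ref{extsection}. Section~\ref{cyclicsection} treats the first non-trivial step of the induction and shows that the candidate normalizer splits. Theorems~\ref{unique}--\ref{simple} are proved in Section~\ref{consequences}. The appendix contains three algebraic lemmas.

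\subsection*{Notation}
The prime $p$ is odd, except in Theorem~\ref{counter} and its proof, and $H^*$ is mod $p$ cohomology. The letter $A$ denotes an elementary abelian $p$-group, and ${}_pM$ is the subgroup of elements of order dividing $p$ in an abelian group $M$.

A space is \emph{of finite type} if it is connected, $\pi_1$ is a finite $p$-group, and its higher homotopy groups are finitely generated $\Z_p$-modules. Such spaces are $p$-complete. If $G$ is a compact Lie group and $\pi_0G$ is a $p$-group, then $BG$ is understood to be $p$-completed. Maximal torus normalizers are completed fiberwise. The discrete approximation to an extended $p$-compact torus $N$ is denoted by $\dN$ \cite[\S3]{DWc}.

For $\eta\colon BA\to U$ we put $U_\eta=\map(BA,U)_\eta$. Given a map from the classifying space of a group to $U$, two elements $x,y$ of order dividing $p$ are \emph{conjugate in $U$}, written $x\sim y$, if they define homotopic maps $B\Z/p\to U$. We use freely that finite subgroups of $\GL_n(\Z_p)$ inject into $\GL_n(\F_p)$.

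\section{Skeleton of the proof of Theorem~\ref{main}}\label{skeleton}

We start with the two results on which the induction rests.

\begin{recol}[Lannes theory \cite{La,Mor}]\label{lannes}
Let $U$ be of finite type with $H^*U$ Noetherian. Homotopy classes $\eta\colon BA\to U$ correspond bijectively to maps of unstable algebras $H^*U\to H^*BA$. The space $U_\eta$ is the limit of a tower of connected $p$-finite spaces whose continuous cohomology is $\cT_\eta H^*U$, the corresponding component of Lannes' functor. This algebra is again Noetherian. Hence:
\begin{enumerate}
\item $\pi_1U_\eta$ is a pro-$p$ group. Its continuous cohomology maps to $\cT_\eta H^*U$ bijectively in degree $1$ and injectively in degree $2$.
\item If $\pi_1U_\eta$ is finite, then $U_\eta$ is of finite type and $H^*U_\eta=\cT_\eta H^*U$.
\item If $\varphi\colon A'\to A$ induces an isomorphism $\cT_{\eta\varphi}H^*U\to \cT_\eta H^*U$, then $U_\eta\to U_{\eta\varphi}$ is an equivalence.
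\end{enumerate}
For $U=BG$ the classes $\eta$ correspond to $\Rep(A,G)$, and $\cT_\eta H^*BG=H^*BC_G(\eta)$.
\end{recol}

\begin{recol}[Normalizers]\label{norm}
Let $N$ be an extended $p$-compact torus such that $\pi_0N$ acts faithfully on the identity component $T$. We call $j\colon BN\to U$ a \emph{normalizer} if $U$ is the classifying space of a $p$-compact group with maximal torus normalizer $j$. For $U$ of finite type this holds if and only if the fiber of $BT\to U$ is $\F_p$-finite with Euler characteristic $|\pi_0N|$. Indeed, this condition makes $\Omega U$ $\F_p$-finite and $T$ a maximal torus, and $\pi_0N$ injects into the Weyl group, which has the same order \cite[Prop.~9.5]{DW94}. A normalizer is onto on $\pi_1$, and every map $B\Z/p\to U$ lifts through it \cite[2.11 and 2.14]{DWc}.

We use \cite[Thm.~1.4]{AGMV} in the following form. \emph{If $j\colon BN\to U$ and $j'\colon BN\to U'$ are normalizers, there is exactly one homotopy class $h\colon U\to U'$ with $hj\simeq j'$, and it is an equivalence.} (Any such $h$ is injective on cohomology by the transfer, so it is an equivalence because $U\simeq U'$.) In particular a homomorphism of $p$-compact groups which identifies maximal tori and Weyl groups is an equivalence.
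\end{recol}

\begin{defn}
Let $N$ be as above, $W=\pi_0N$ and $V={}_p\dT$. Let $Z$ be a proper subgroup of $V$ which is fixed pointwise by $W$. A map $f\colon BN\to U$ to a space of finite type is \emph{$Z$-admissible} if the following hold for all $A$.
\begin{enumerate}
\item[(A1)] The map $\Hom(A,V)/W\to[BA,U]$ is injective.
\item[(A2)] If $\mu\colon A\to V$ has image in $Z$, then evaluation $U_{f\mu}\to U$ is an equivalence.
\item[(A3)] For every other $\mu\colon A\to V$, the induced map $BC_N(\mu)\to U_{f\mu}$ is a normalizer.
\end{enumerate}
\end{defn}

By (A2) we may replace $BN$ and $U$ by components of the spaces of maps from $BZ$. The group $BZ$ then acts on both by translation, and $f$ is equivariant.

\begin{thm}[Extension Theorem]\label{ext}
Let $H$ be a compact connected Lie group with maximal torus normalizer $N$, and let $f\colon BN\to U$ be $Z$-admissible. If $Z={}_pZ(H)$ and $H/Z(H)\cong\PU(p)$, assume also that every map $B\Z/p\to U$ factors through $f|_{BV}$. Then $f|_{BT}$ extends, up to homotopy, to a map of $BZ$-spaces $g\colon BH\to U$. Furthermore every element of order $p$ in $N$ is conjugate in $U$ to an element of $V$.
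\end{thm}

In Section~\ref{compsection} we attach an integer $\delta(U)$ to every space $U$ of finite type with Noetherian cohomology. It equals $-\dim X$ for $U=BX$, it is unchanged on passing to the universal cover, and it is at most the Castelnuovo--Mumford regularity $\reg H^*U$. Symonds \cite[Thm.~0.1]{Sy} proved that
\begin{equation}\label{symonds}
\reg H^*BC\le-\dim C\qquad\text{for every compact Lie group }C.
\end{equation}

\begin{thm}[Comparison Theorem]\label{comp}
Let $Z$ be elementary abelian of rank $z$, and let $g\colon\cB\to U$ be a map of $BZ$-spaces. Assume the following.
\begin{enumerate}
\item $U$ is simply connected of finite type, $H^*U$ is Noetherian, $\delta(U)<-z$, and the orbit map $BZ\to U$ is essential on every subgroup of order $p$.
\item $\cB$ is a finite non-empty disjoint union of classifying spaces of $p$-compact groups of dimension greater than $z$, and no essential map $B\Z/p\to\cB$ becomes null in $U$.
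\item If $\eta\colon B\Z/p\to U$ does not factor through the orbit map, then the preimage of $U_\eta$ in $\map(B\Z/p,\cB)$ maps to $U_\eta$ by an equivalence.
\end{enumerate}
Then $g$ is an equivalence.
\end{thm}

We now set up the induction in the Lie case.

\begin{construction}[The candidate normalizer]\label{setup}
Let $G$ be a compact connected Lie group with maximal torus $T_G$ and $\Z_p$-reflection group $(W,L)$. Put $V={}_pT_G=L/p$. For $E\subseteq V$ write $C(E)=C_G(E)$, let $W_E$ be the pointwise stabilizer of $E$, and let $W_E^0$ be its subgroup generated by reflections. Then $W_E^0$ is the Weyl group of the identity component of $C(E)$, and $\pi(E)=\pi_0C(E)$ equals $W_E/W_E^0$. In particular $C(V)=T_G$.

Let $Y$ be a $p$-complete space with the cohomology of $BG$, and fix an isomorphism. Since $H^1Y=0$, the space $Y$ is simply connected of finite type. Let $\nu\colon BV\to Y$ correspond to $V\subseteq G$, and put $Y_E=Y_{\nu|E}$. By Recollection~\ref{lannes}, $Y_V$ has the cohomology of $BT_G$. Thus $Y_V=BT$ for a $p$-compact torus $T$, and the canonical map $BV\to Y_V$ identifies $V$ with ${}_p\dT$.

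The action of $W$ on $V$ preserves the class of $\nu$. So $W$ acts on $Y_V$, and evaluation gives a map
\[
f\colon BN=(Y_V)_{hW}\longrightarrow Y .
\]
The lattice $L'=\pi_1T$ satisfies $L'/p\cong V$ as $W$-modules. By Lemma~\ref{lattice}, $(W,L')$ is a reflection group with the same reflections and the same rational type as $(W,L)$.

Let $N_E\subseteq N$ be the preimage of $W_E$. Applying $\map(BE,-)$ to $f$ gives
\[
f_E\colon BN_E\longrightarrow Y_E .
\]
The map $f_V$ is an equivalence by construction, and hence so is $f_E$ whenever $W_E=1$. We have $[BA,Y_E]=\Rep(A,C(E))$, and $W_E$ controls the fusion of $C(E)$ in $T_G$, so $f_E$ satisfies (A1). By Recollection~\ref{lannes}(3), the map induced by $f_E$ on the components of $\mu\colon A\to V$ identifies with $f_{E+\mu(A)}$. In particular (A2) holds with $Z=E$.
\end{construction}

\begin{prop}\label{induction}
For every $E\subseteq V$ the map $f_E$ is a normalizer.
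\end{prop}

\begin{proof}[Proof, using Sections~\ref{compsection}--\ref{cyclicsection} and \ref{appendix}]
We use descending induction on $E$. The case $W_E=1$ was noted above. The case where $|W_E|=p$ and $E=V^{W_E}$ is Proposition~\ref{cyclic}. Assume that we are in neither case.

\emph{Step 1: The fundamental group.} Put $\Pi=\pi_1Y_E$. This is a pro-$p$ group, so $f_E$ induces a homomorphism $\rho\colon\pi(E)\to\Pi$. By Lemma~\ref{components}(3), $\pi(E)$ is generated by the images of the groups $\pi(E')$ with $E'\supsetneq E$. Looking at $H^1$ we see that the images of the groups $\pi_1Y_{E'}$ generate $\Pi$ modulo its Frattini subgroup. By induction they lie in the image of $\rho$, so $\rho$ is onto.

The groups $\Pi$ and $\pi(E)$ both have Frattini quotient $F=(H^1BC(E))^*$. For either group $P$, with Frattini subgroup $\Phi$, the five-term exact sequence and Recollection~\ref{lannes}(1) show that $\Phi/\Phi^p[\Phi,P]$ is dual to the kernel of $H^2BF\to H^2BC(E)$. For $P=\pi(E)$ we have $\Phi^p[\Phi,P]=1$ by Lemma~\ref{components}(1). Hence $|\Pi|\ge|\pi(E)|$, and $\rho$ is an isomorphism. Therefore $Y_E$ is of finite type with the cohomology of $BC(E)$, and $f_E$ is $E$-admissible.

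\emph{Step 2: The universal cover.} Let $U$ be the universal cover of $Y_E$. By Step~1 the pullback of $f_E$ to $U$ is a map $f^0\colon BN^0\to U$, where $N^0$ is the preimage of $W_E^0$. Over the component of $\mu\colon A\to V$ the space $\map(BA,U)$ is a principal $\Pi$-cover, and $\map(BA,BN^0)$ is its pullback along $f_{E+\mu(A)}$. The latter map is onto on $\pi_1$, so the components of the two covers correspond bijectively. Thus $f^0$ is $E$-admissible too.

By Lemma~\ref{lattice} and \cite[Thm.~11.1]{AGMV} there is a compact connected Lie group $H$ with $\Z_p$-reflection group $(W_E^0,L')$. Its maximal torus normalizer is split at $p$ \cite{An}, and $N^0$ is split by Proposition~\ref{split}, so we may identify the two.

To check the extra hypothesis in the Extension Theorem, suppose that $W_E^0$ has type $A_{p-1}$ and that $E=V^{W_E^0}$. View $\pi(E)$ as the stabilizer in $W_E$ of a chamber for $W_E^0$. This $p$-group acts trivially on the Dynkin diagram, hence on the coroots of $W_E^0$. It also acts trivially on $L^{W_E^0}$, whose reduction mod $p$ lies in $E$. So $\pi(E)=1$, and every element of order $p$ in $C(E)$ is conjugate into $V$, as required. We thus obtain a map of $BE$-spaces $g\colon BH\to U$ extending $f^0|_{BT}$.

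\emph{Step 3: Every $\eta\colon B\Z/p\to U$ factors through $BV$.} The projection of $\eta$ to $Y_E$ corresponds to an element $y\in C(E)$ on which $H^1BC(E)$ vanishes. So the image of $y$ in $\pi(E)$ lies in the Frattini subgroup, which is the commutator subgroup. An automorphism of a compact connected Lie group preserves some maximal torus and chamber (cf.\ \cite[\S7]{St}). Hence, by Lemma~\ref{components}(2), a conjugate of $y$ lies in $C(E')$ for some $E'\supsetneq E$. The projection of $\eta$ therefore factors through $Y_{E'}$, and by induction through $BN_{E'}$. It follows that $\eta$ factors through $f^0$, and the last statement of the Extension Theorem applies.

\emph{Step 4: Conclusion.} By Step~3 and (A1), $g$ is bijective on homotopy classes of maps from $B\Z/p$. For $t\in V\setminus E$ the map $BC_H(t)\to U_t$ identifies maximal tori, and both Weyl groups are the stabilizer of $t$ in $W_E^0$. So this map is an equivalence. By \eqref{symonds},
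\begin{equation}\label{bound}
\delta(U)=\delta(Y_E)\le\reg H^*BC(E)\le-\rk V<-\rk E .
\end{equation}
The Comparison Theorem now shows that $g$ is an equivalence. The fiber of $BT\to Y_E$ consists of $|\pi(E)|$ copies of that of $BT\to BH$. It is $\F_p$-finite with Euler characteristic $|W_E|$, so $f_E$ is a normalizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \cite[Thms.~1.2 and 12.1]{AGMV} we have $BX\simeq BG\times BX_2$, where $G$ is a compact connected Lie group and $H^*BX_2$ is polynomial on generators of even degree. If $T_2$ is a maximal torus of $X_2$, then $H^*BT_2$ is finite and free over $H^*BX_2$.

For any connected $p$-compact group with maximal torus $T$, the centralizer of $\nu\colon V={}_p\dT\to T$ is $T$, and the Weyl group is the stabilizer of the conjugacy class of $\nu$ in $\GL(V)$; see \cite[Thm.~7.6]{DWc} and \cite[Prop.~3.4]{DWs}. Hence the component $Y'$ of $\map(B{}_p\dT_2,Y)$ corresponding to ${}_p\dT_2\to X$ has the cohomology of $BG\times BT_2$. By Proposition~\ref{induction} with $E=0$, the space $\Omega Y'$ is $\F_p$-finite. Since $H^*Y'$ is finite and free over $H^*Y$, the Eilenberg--Moore spectral sequence shows that the fiber of $Y'\to Y$ is $\F_p$-finite. So $\Omega Y$ is $\F_p$-finite, and $Y=BX'$ with $X'$ connected.

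The subgroup $V\to X'$ corresponding to $V=L_X/p\to X$ has as centralizer a torus $T'$ with ${}_p\dT'=V$. A maximal torus containing $T'$ centralizes $V$, so $T'$ is maximal. The description of Weyl groups just recalled gives the first isomorphism of the theorem, and Lemma~\ref{lattice} gives the second. Finiteness follows from \cite[Thm.~1.1]{AGMV} and the Jordan--Zassenhaus theorem.
\end{proof}

\section{The Comparison Theorem}\label{compsection}

In this section we define $\delta$ and prove Theorem~\ref{comp}. The invariant $\delta$ is a version of the Gorenstein shift of \cite{DGI} which makes sense without any duality.

By a local system we mean a local system of cochain complexes over $\F_p$, in the derived sense. A complex is \emph{finite} if its cohomology has finite total dimension, and $\tp$ denotes the top degree of that cohomology. For a local system both terms refer to the stalk.

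\begin{lemma}\label{top}
Let $U$ be of finite type and let $\Psi$ be an exact functor from finite local systems on $U$ to complexes, with $\Psi(\F_p)$ finite and non-zero. Then for every finite $\cE\ne0$ the complex $\Psi(\cE)$ is finite, and $\tp\Psi(\cE)=\tp\Psi(\F_p)+\tp\cE$.
\end{lemma}

\begin{proof}
Since $\pi_1U$ is a $p$-group, the Postnikov filtration of $\cE$ refines to one with quotients $\F_p[-i]$, $i\le\tp\cE$. This gives finiteness and the upper bound. The fiber of the last quotient map $\cE\to\F_p[-\tp\cE]$ obeys the same bound, so $\Psi$ of this map is onto on cohomology in the asserted degree.
\end{proof}

Suppose that $\cE\neq0$ and $C^*(U;\cE)$ are both finite. The latter is non-zero, because the lowest cohomology group of the stalk has non-zero invariants. Define
\[
\delta(U)=\tp C^*(U;\cE)-\tp\cE .
\]
Applying Lemma~\ref{top} to $C^*(U;\cE\otimes\cE')$ shows that this is independent of $\cE$.

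For a class $\zeta\in H^*U$ of positive even degree, let $\cK(\zeta)$ be the cone of $\zeta\colon\F_p[-|\zeta|]\to\F_p$. Its stalk has cohomology in degrees $0$ and $|\zeta|-1$. Put $\cK(\zeta_1,\dots,\zeta_s)=\bigotimes_i\cK(\zeta_i)$. There is a spectral sequence from the Koszul homology of $H^*U$ to the cohomology with these coefficients, and likewise for pairs. The abutment is therefore finite whenever the untwisted cohomology is a finite $\F_p[\zeta_1,\dots,\zeta_s]$-module.

Recall that $\reg H^*U$ is the largest $i+j$ such that the local cohomology $H^i_{\mathfrak m}(H^*U)$ is non-zero in degree $j$.

\begin{lemma}\label{delta}
Let $U$ be of finite type with $H^*U$ Noetherian.
\begin{enumerate}
\item $\delta(U)$ is defined, and $\delta(U)\le\reg H^*U$.
\item The universal cover of $U$ has Noetherian cohomology and the same $\delta$.
\item If $U=BX$ for a $p$-compact group $X$, then $\delta(U)=-\dim X$.
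\end{enumerate}
\end{lemma}

\begin{proof}
For (1) take $\cE=\cK(\zeta_1,\dots,\zeta_s)$ for a system of parameters. The Koszul complex of $H^*U$ is finite, so it is unchanged when $H^*U$ is replaced by its local cohomology complex. Its homology thus lies in total degrees at most $\reg H^*U+\tp\cE$. For (2), let $q$ be the covering map. Then $q_*\F_p$ is a finite extension of constant systems in degree $0$. So the cohomology of the cover is finite over $H^*U$, and Lemma~\ref{top} applies to $C^*(U;\cE\otimes q_*\F_p)$. For (3) take the pushforward of $\F_p$ from a point, which has stalk $C^*(X)$ and cohomology $\F_p$.
\end{proof}

We need three facts about a connected Noetherian unstable algebra $R$. Call $\eta\colon R\to H^*BA$ \emph{finite} if it makes $H^*BA$ a finite $R$-module.
\begin{enumerate}
\item[(R1)] Up to isomorphism there are finitely many finite $\eta$, and an element killed by all of them is nilpotent \cite{Re,BZ}.
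\item[(R2)] For any $\eta$, the elements of $A$ on which $\eta$ is trivial form a subgroup $A_0$, and $\eta$ is inflated from a finite map to $H^*B(A/A_0)$ \cite[\S4]{DW92}.
\item[(R3)] Let $M$ be an unstable $R$-module which is finitely generated over $R$. An ideal killed by every finite $\eta$ with $\cT_\eta M\ne0$ acts nilpotently on $M$ \cite[\S\S1--2]{He}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{comp}]
Let $\bar\cB\to\bar U$ be the map of Borel constructions over $K=K(Z,2)$, and let $\alpha_1,\dots,\alpha_z$ be a basis of $H^2K$. Put
\[
R=H^*U,\qquad M=H^*(U,\cB),\qquad \bar M=H^*(\bar U,\bar\cB).
\]
By (R1) and (R2), $H^*BZ$ and $H^*\cB$ are finite over $R$, and hence so is $M$. It suffices to prove that $\bar M=0$, since $g$ is then an $\F_p$-equivalence between $p$-complete spaces.

\emph{Step 1: The kernel $I$ of $R\to H^*BZ$ acts nilpotently on $M$.} Since $\cT$ is exact, $\cT_\eta M=0$ for the maps $\eta$ in hypothesis (3). Suppose that $\cT_\eta M\neq0$ for some $\eta\colon BA\to U$. Lannes' functor for a direct sum is the composite of those for the summands, so each $a\in A$ is conjugate in $U$ to an element $z_a\in Z$. The map $B(Z\times A)\to U$ given by the action is null on every $(z_a^{-1},a)$. By (R2) it factors through the orbit map, and so does $\eta$. Now apply (R3).

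\emph{Step 2: $\bar M$ is a Noetherian $H^*K$-module.} The action of $BZ$ makes $R$ and $M$ compatible comodules over $H^*BZ$. The ideal $I$ is a subcomodule, and $D=R/I$ is a Hopf subalgebra of $H^*BZ$. Each $I^kM/I^{k+1}M$ is a finite $D$-module with a compatible coaction. By the structure theorem for relative Hopf modules \cite{Ta}, it is coinduced from a finite dimensional comodule over the finite dimensional Hopf algebra $H^*BZ\otimes_D\F_p$.

Dually, $H_*(U,\cB)$ has a finite filtration whose quotients are induced from finite dimensional modules over a finite dimensional subalgebra $\Theta$ of
\[
H_*BZ=\bigl(\Lambda(e)\otimes\F_p[\gamma_0,\gamma_1,\dots]/(\gamma_0^p,\gamma_1^p,\dots)\bigr)^{\otimes z},\qquad |e|=1,\quad|\gamma_j|=2p^j .
\]
We may enlarge $\Theta$ to the tensor factor generated by the classes $e$ and $\gamma_j$ with $j<h$, for some $h$. Then $\Ext_\Theta(\F_p,\F_p)$ is a Noetherian quotient of $\Ext_{H_*BZ}(\F_p,\F_p)$. By change of rings, the $E_2$-term of the bar spectral sequence
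\[
\Ext_{H_*BZ}(H_*(U,\cB),\F_p)\Longrightarrow\bar M
\]
is a Noetherian module over $\Ext_{H_*BZ}(\F_p,\F_p)$. This spectral sequence is a module over the one for a point. The latter converges to $H^*K$ and collapses, by Cartan's computation of $H^*K$. So $E_\infty$ is a Noetherian module over the associated graded ring of $H^*K$, and the claim follows.

\emph{Step 3: $\bar M$ is finite over $\F_p[\alpha_1,\dots,\alpha_z]$.} Assume from now on that $\bar M\ne0$. By the Cartan formula the annihilator $J\subseteq H^*K$ of $\bar M$ is closed under Steenrod operations. By Step~2, $H^*K/J$ is then a Noetherian unstable algebra. Let $\eta\colon H^*K/J\to H^*BA$ be finite. As $p$ is odd, the classes $\eta(\alpha_i)$ are linear forms on $A$ modulo nilpotents. If they had a common non-trivial zero, they would vanish on a subgroup of order $p$. The $\alpha_i$ generate $H^*K$ as an unstable algebra, so $\eta$ would be trivial on that subgroup, contrary to finiteness. Thus $H^*BA$ is finite over $\F_p[\alpha_1,\dots,\alpha_z]$. By (R1) the same holds for $H^*K/J$, and hence for $\bar M$.

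\emph{Step 4: Counting degrees.} Put $\cK=\cK(\alpha_1,\dots,\alpha_z)$, so that $\tp\cK=z$. By Step~3 the complex $C^*(\bar U,\bar\cB;\cK)$ is finite. The lowest non-zero group of $\bar M$ injects into its cohomology, and $\bar M^0=0$. Hence
\[
b=\tp C^*(\bar U,\bar\cB;\cK)\ge1 .
\]
Let $\cE$ be the Koszul system on $U$ of a system of parameters for $R$, and let $q\colon U\to\bar U$ be the projection. The stalk of $q_*\cE$ is $C^*(BZ;\cE)$. It is finite, with top degree $\tp\cE$ because $\delta(BZ)=0$. Base change and the projection formula give
\[
C^*(\bar U,\bar\cB;\cK\otimes q_*\cE)\simeq C^*(U,\cB;q^*\cK\otimes\cE).
\]
By Lemma~\ref{top} the left-hand side has top degree $b+\tp\cE$. On the other hand $U$ and all components of $\cB$ have $\delta<-z$. Their cohomology with coefficients in $q^*\cK\otimes\cE$ thus vanishes in degrees $\ge\tp\cE$, and the right-hand side has top degree at most $\tp\cE$. So $b\le0$, a contradiction.
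\end{proof}

\section{The Extension Theorem}\label{extsection}

Let $f\colon BN\to U$ be $Z$-admissible. Taking Borel constructions for $BZ$ gives a map $\bar f\colon B\bar N\to\bar U$ over $K=K(Z,2)$, where $\bar N=N/Z$. Let $\alpha\in H^2(\bar U;Z)$ be the class of $\bar U\to K$. Then $\bar f^*\alpha$ is the class of the central extension $N\to\bar N$. The first lemma does not assume that $N$ comes from a Lie group.

\begin{lemma}\label{quot}
\begin{enumerate}
\item No element of order $p$ in $\dN\setminus\dT$ is conjugate in $U$ to an element of $Z$.
\item For every non-trivial $D\subseteq V/Z$, the map $BC_{\bar N}(D)\to\bar U_{\bar f|D}$ is a normalizer.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $y$ be a counterexample. Translating by $Z$ we may assume that $y\sim1$. Since $y$ acts unipotently and non-trivially on $V$, there is $v\in V$ such that $x=[v,y]$ is non-trivial and commutes with $y$. By (A2) for the trivial homomorphism, the restriction of $f$ to $\langle x\rangle\times\langle y\rangle$ factors through the projection onto $\langle x\rangle$. So $x\sim xy=vyv^{-1}\sim1$, contradicting (A1).

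(2) Choose a lift $\sigma\colon D\to V$. The spaces $\map(BD,B\bar T)_{\mathrm{incl}}\simeq B\bar T$ and $\bar U_{\bar f|D}$ both fiber over $\map(BD,K)_0\simeq K\times B\Hom(D,Z)$. The first fiber consists of a copy of $BT$ for each lift $\sigma+\lambda$, $\lambda\in\Hom(D,Z)$. The second is the union of the components $U_{f(\sigma+\lambda)}$. It follows that $\bar U_{\bar f|D}$ is of finite type. It also follows that the fiber of $B\bar T\to\bar U_{\bar f|D}$ consists of a copy of the fiber of $BT\to U_{f\sigma}$ for each $\lambda$ with $f(\sigma+\lambda)\simeq f\sigma$. By (A1) there are $|W_D:W_{\sigma(D)}|$ such $\lambda$. By (A3) the fiber is then $\F_p$-finite with Euler characteristic $|W_D|$.
\end{proof}

For the rest of the section we assume the hypotheses of Theorem~\ref{ext}. Put $\bar H=H/Z$, and write $C(-)$ for centralizers in $\bar H$. Call an element of order $p$ in $\bar H$ \emph{good} if it lifts to an element of order $p$ in $H$, that is, if it is conjugate into $V/Z$.

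For $1\neq D\subseteq V/Z$, Lemma~\ref{quot} and Recollection~\ref{norm} give a unique equivalence $BC(D)\to\bar U_{\bar f|D}$ under $BC_{\bar N}(D)$. Composing with evaluation we get
\[
\varphi_D\colon BC(D)\longrightarrow\bar U .
\]
This is the only homotopy class which restricts to $\bar f$ on $BC_{\bar N}(D)$, as one sees by applying $\map(BD,-)$ to any such class. For a good element $x$ we define $\varphi_x\colon BC(x)\to\bar U$ by conjugating $x$ into $V/Z$. By uniqueness, and since $\bar N$ controls fusion in $\bar T$, this is independent of the choice. In particular $\varphi_{hxh^{-1}}\circ Bc_h\simeq\varphi_x$ for $h\in\bar H$, where $c_h$ is conjugation by $h$.

Let $Q$ be a discrete $p$-toral group. Every map $BQ\to BC(x)$ comes from a homomorphism $\rho$, and its component in the mapping space is the classifying space of the centralizer of $\rho$ \cite[Thm.~1.1]{JMO95}. Suppose that $\rho$ sends a central element $x'$ of order $p$ to $x$. The map $\varphi_x$ induces an equivalence $\map(B\Z/p,BC(x))_x\to\bar U_x$. Taking homotopy fixed points for $Q/\langle x'\rangle$ we obtain
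\begin{equation}\label{centric}
BC(\rho Q)\simeq\map(BQ,BC(x))_{B\rho}\xrightarrow{\ \simeq\ }\map(BQ,\bar U)_{\varphi_x\circ B\rho}.
\end{equation}

The next lemma adapts \cite[Lems.~3.2 and 3.3]{AGMV} so that only good elements are used.

\begin{lemma}\label{agree}
Suppose that $Z={}_pZ(H)$. Let $x,y$ be commuting good elements, and let $P\subseteq C(x,y)$ be discrete $p$-toral. Then $\varphi_x|_{BP}\simeq\varphi_y|_{BP}$.
\end{lemma}

\begin{proof}
If $\langle x,y\rangle$ is toral we conjugate it into $V/Z$. Both maps then restrict to $\varphi_{\langle x,y\rangle}$ on $BC(x,y)$, by uniqueness.

In general choose a maximal torus $T_P$ of $C(x,y)$ normalized by $P$. Its preimage in $H$ is abelian, so its good elements together with $1$ form a $P$-invariant elementary abelian group. If this group is non-trivial, it contains a good element $\xi$ centralized by $P$. The groups $\langle x,\xi\rangle$ and $\langle y,\xi\rangle$ are toral, so $\varphi_x\simeq\varphi_\xi\simeq\varphi_y$ on $BP$.

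Suppose then that $T_P$ has no good element. Let $C_0\subseteq H$ be the identity component of the preimage of $C(x,y)$. The elements of order $p$ in a maximal torus of $C_0$ are central in $H$. So $C_0$ has trivial Weyl group and is a torus. Moreover the image of $\langle x,y\rangle$ in each simple factor of $H/Z(H)$ is non-toral. Otherwise $C_0$ would contain a maximal torus of a simple normal subgroup of $H$, and hence a non-central element of order $p$.

By \cite[Thms.~8.2(3), 8.5 and 8.10]{AGMV}, the centralizer of a non-toral elementary abelian subgroup of rank two in a simple center-free group has non-abelian identity component, with one exception. The exception is the subgroup $\Gamma=\langle\beta,\gamma\rangle$ of $\PU(p)$, where $\beta=\operatorname{diag}(1,\zeta,\dots,\zeta^{p-1})$, $\zeta=e^{2\pi i/p}$, and $\gamma$ is the cyclic permutation matrix. It is self-centralizing, with Weyl group $\SL_2(\F_p)$.

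Thus $H/Z(H)=\PU(p)^k$. After conjugation we may assume that $x$ maps to $(\beta,\dots,\beta)$ and that $C(x,y)$ lies in the preimage $\Lambda\subseteq\bar N$ of $\Gamma^k$. Choose $h=h_1\cdots h_k$, with $h_i$ in the $i$th simple factor and normalizing $\Lambda$, such that $hyh^{-1}$ also maps to $(\beta,\dots,\beta)$. On $BC(x,y)$ we have $\varphi_x\simeq\bar f$ and $\varphi_y\simeq\bar f\circ Bc_h$. It remains to prove that the class of $\bar f|_{B\Lambda}$ is invariant under each $h_i$.

If $k\ge2$, choose $j\ne i$ and let $x_j\in V/Z$ be the image of the matrix $\beta$ in the $j$th factor. Then $C(x_j)$ contains both $\Lambda$ and $h_i$, and $\varphi_{x_j}$ extends $\bar f|_{B\Lambda}$. This gives the invariance.

If $k=1$, then $\bar H=\PU(p)\times T_0$ for a torus $T_0$, and $\Lambda=\Gamma\times T_0$. We may replace $\Lambda$ by $\dL=\Gamma\times\dT_0$. Since $Z={}_pZ(H)$, the good elements of $\dL$ are exactly the non-trivial elements of $\Gamma$. The transvection $\gamma\mapsto\beta\gamma$ fixing $\beta$ and $\dT_0$ is induced by an element of $\bar T$, so it preserves $\bar f|_{B\dL}$. We construct a second transvection.

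By the extra hypothesis of Theorem~\ref{ext} and Lemma~\ref{quot}(1), $\gamma$ is conjugate in $\bar U$ to a non-trivial $t\in V/Z$. The map $\bar f|_{B\dL}$ lifts by adjointness to $\bar U_\gamma=\bar U_t\simeq BC(t)$. Hence $\bar f|_{B\dL}\simeq\varphi_t\circ B\rho$ for some $\rho\colon\dL\to C(t)$ with $\rho(\gamma)=t$. Applying \eqref{centric} to $\beta$ and to $t$, we find that $B\dL\to BC(\rho\dL)$ is an $\F_p$-equivalence. So $\rho$ is injective, and $\rho\dL$ contains every $p$-element of its centralizer.

The centralizer of $\rho\dT_0$ in $C(t)$ has maximal rank, so it has a discrete $p$-toral subgroup properly containing $\rho\dL$. Some element of that subgroup normalizes $\rho\dL$ without lying in it. It induces an automorphism $\theta\neq1$ of $\dL$ of $p$-power order, which fixes $\gamma$ and $\dT_0$ and preserves $\bar f|_{B\dL}$. Then $\theta$ preserves $\bar f^*\alpha$, hence the good elements, hence $\Gamma$. So $\theta$ is a transvection of $\Gamma$ fixing $\gamma$. The two transvections generate $\SL_2(\F_p)$, which finishes the proof.
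\end{proof}

\begin{proof}[Proof of Theorem~\ref{ext}]
Let $S\subseteq\bar N$ be a maximal discrete $p$-toral subgroup of $\bar H$. We first extend $\bar f|_{BS}$ to a map $\bar g\colon B\bar H\to\bar U$. If $Z\ne{}_pZ(H)$, there is a good central element $x$ and we take $\bar g=\varphi_x$. So assume that $Z={}_pZ(H)$.

Let $\mathcal O$ be the orbit category of the centric subgroups in the fusion system of $\bar H$ over $S$. There is a functor $\tilde B$ on $\mathcal O$, with $\tilde BP\simeq BP$, and an $\F_p$-equivalence $\hocolim\tilde B\to B\bar H$ extending the inclusion of $BS$ \cite[Prop.~4.6 and Thm.~9.10]{BLO}.

Choose a non-trivial $x\in V/Z$ centralized by $S$. Then $x\in Z(P)$ for every centric $P$. If $P$ is centric and $hPh^{-1}\subseteq S$, then also $y=h^{-1}xh\in Z(P)$. By Lemma~\ref{agree},
\[
\bar f\circ Bc_h\simeq\varphi_x\circ Bc_h\simeq\varphi_y\simeq\varphi_x\simeq\bar f\qquad\text{on }BP.
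\]
So $\Psi(P)=\map(\tilde BP,\bar U)_{\bar f}$ is a functor on $\mathcal O^{\mathrm{op}}$, and we need $\holim\Psi\ne\emptyset$. By \eqref{centric}, the natural map $BZ(P)\to\Psi(P)$ is a $p$-completion. Put $\cZ(P)=Z(P)$ and $\cR=\pi_2\Psi\otimes\Q$. There is an exact sequence of functors
\[
0\to\pi_2\Psi\to\cR\to\cZ\to\pi_1\Psi\to0 .
\]
Levi and Libman \cite{LL} proved that $\lim^i_{\mathcal O}\cZ=0$ for $i\ge2$, for every saturated fusion system over a discrete $p$-toral group. Hence the rational vector space $\lim^3\cR$ is a hypercohomology group of the complex $\cR\to\cZ$. That group is derived $p$-complete, because the values of $\pi_1\Psi$ and $\pi_2\Psi$ are. So $\lim^3\cR=0$.

By obstruction theory \cite{Wo}, the rationalized diagram $\Psi_\Q(P)=K(\cR(P),2)$ has a point in its homotopy limit. The homotopy fibers of $\Psi\to\Psi_\Q$ over this point form a diagram of spaces $K(Z(P),1)$, with fundamental group functor $\cZ$. Its homotopy limit is non-empty since $\lim^2\cZ=0$. This gives $\bar g$.

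Restriction from $B\bar H$ to $BS$ is injective on cohomology, so $\bar g^*\alpha$ is the class of the extension $H\to\bar H$. We can therefore make $\bar g$ a map over $K$. Let $g\colon BH\to U$ be the map of fibers. It agrees with $f$ on $BT$ up to homotopy, since $H^1(B\bar T;Z)=0$.

Finally let $y\in N$ have order $p$. We may assume that its image $\bar y$ lies in $S$. Choose $t\in V$ conjugate to $y$ in $H$. Using $\bar g$ we see that $\bar y\sim\bar t$ in $\bar U$. Hence $y$ is conjugate in $U$ to an element of $tZ\subseteq V$.
\end{proof}

\section{Weyl groups of order $p$ and the splitting of the normalizer}\label{cyclicsection}

We return to the notation of Construction~\ref{setup}. This section does not use Proposition~\ref{induction}.

\begin{prop}\label{cyclic}
If $W_E=\langle w\rangle$ has order $p$ and $E=V^w$, then $f_E\colon BN_E\to Y_E$ is an equivalence.
\end{prop}

\begin{proof}
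The pro-$p$ group $\pi_1Y_E$ has Frattini quotient $\Z/p$, and $H^2B\Z/p$ injects into $H^2BC(E)$. The five-term exact sequence gives $\pi_1Y_E=\Z/p$. So $Y_E$ is of finite type with the cohomology of $BC(E)$. Since $W_{E'}=1$ for $E'\supsetneq E$, the map $f_E$ is $E$-admissible. We use bars for quotients by $E$, and first note that
\begin{equation}\label{image}
(V/E)^w\subseteq(1-w)(\dT/E).
\end{equation}
Indeed, $\dT_1=(1-w)\dT$ is a divisible $\Z_p[\zeta]$-module, with $w$ acting as $\zeta$. If $v\in V$ and $(1-w)v\in E$, choose $v_1\in\dT_1$ with $(1-w)v_1=(1-w)v$. Then $v_1$ is killed by $(1-\zeta)^2$, which divides $p$. So $v-v_1\in V^w=E$.

We claim that no element $y\in\dN_E\setminus\dT$ of order $p$ is conjugate in $Y_E$ to an element $t\in V$. Suppose otherwise. Then $t\notin E$ by Lemma~\ref{quot}(1). Choose $v\in V\setminus E$ with $(1-w)v\in E$. The group $A=\langle\bar v,\bar y\rangle$ is elementary abelian of rank two, with non-abelian preimage in $\dN_E$.

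By Lemma~\ref{quot}(2), $(\bar Y_E)_{\bar y}=(\bar Y_E)_{\bar t}$ has maximal torus normalizer $C_{\bar N_E}(\bar t)$. This is itself a $p$-compact group, so the two agree by Recollection~\ref{norm}. By adjointness there is thus a homomorphism $\rho\colon A\to\dN_E/E$ with
\[
\rho(\bar y)=\bar t\qquad\text{and}\qquad\bar f_E\circ B\rho\simeq\bar f_E|_{BA}.
\]
Comparing the pullbacks of $\alpha$ shows that $\rho(A)$ has non-abelian preimage. So $\rho(\bar v)\notin\dT/E$, and $\bar t$ is fixed by $w$.

By \eqref{image}, for all $i$ the element $\bar y\bar v^i$ is conjugate to $\bar y$ in $\dN_E/E$, and $\rho(\bar v)\bar t^{\,i}$ is conjugate to $\rho(\bar v)$. So in $\bar Y_E$ we have $\bar y\bar v^i\sim\bar y$ and $\bar v\bar y^i\sim\bar v$. Therefore
\[
\bar v\sim\bar v\bar y\sim\bar y\sim\bar y\bar v^{-1}=(\bar v\bar y^{-1})^{-1}\sim\bar v^{-1}.
\]
Lifting to $Y_E$ and using (A1), we find that $v^{-1}E$ meets the orbit $\langle w\rangle v\subseteq vE$. This is absurd, and the claim follows.

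Let $U$ be the universal cover of $Y_E$, and let $g\colon\cB\to U$ be the pullback of $f_E$. We do not yet know that $\cB$ is connected. Hypotheses (1) and (2) of the Comparison Theorem hold, with $Z=E$, by the estimate \eqref{bound}, by (A1) and by Lemma~\ref{quot}(1). A map $\eta\colon B\Z/p\to U$ projects to a class on which $H^1Y_E$ vanishes, hence to the class of some $t\in V$. If $\eta$ does not factor through $BE$, then $t\notin E$. By the claim and (A1), only one component of $\map(B\Z/p,BN_E)$ lies over $(Y_E)_t$, and it maps by the equivalence $f_{E+\langle t\rangle}$. Pulling back to $U$ gives hypothesis (3). So $g$ is an equivalence, and hence so is $f_E$.
\end{proof}

For a connected $p$-compact group the following is Andersen's theorem \cite{An}. We need it before $Y$ is known to be one, and argue with the Coxeter presentation in the manner of Tits \cite{Ti}.

\begin{prop}\label{split}
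The extension $\dT\to\dN\to W$ splits.
\end{prop}

\begin{proof}
Lift the simple reflections $s_i$ of $G$ to involutions $n_i\in\dN$, which is possible as $p$ is odd. Let $m$ be the order of $w=s_is_j$, for $i\ne j$. It suffices to show that $t=(n_in_j)^m\in\dT$ is trivial. Suppose that it is not.

The element $t$ is inverted by both $s_i$ and $s_j$. So these reflections have the same $(-1)$-eigenline in $V$, that is, their coroots in $L$ are proportional mod $p$. Their $2\times2$ Cartan matrix is then singular mod $p$, which forces $p=m=3$. A third node of the Dynkin diagram joined to one of $i,j$ would give a root which vanishes on one of the two coroots and is a unit on the other. So $\{i,j\}$ is a component of type $A_2$.

Its coroot lattice is not saturated in $L$, so $L$ contains its coweight lattice, which then splits off as a direct factor of $(W,L)$. Put $E=V^w$. On the reduction of this factor $w$ fixes only the line spanned by the coroots, and the reflections invert that line. Hence $W_E=\langle w\rangle$, and $f_E$ is an equivalence by Proposition~\ref{cyclic}.

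The cyclic permutation matrix in $\SU(3)$ gives an element of order $3$ in $C(E)\setminus T_G$. Hence $\dN_E$ contains an element $un_in_j$ of order $3$, with $u\in\dT$. This means that $t$ lies in $(1+w+w^2)\dT$. That group is fixed by $s_i$, because $L'^{\,w}=L'^{\langle s_i,s_j\rangle}$. So $t=t^{-1}$, a contradiction.
\end{proof}

\section{Consequences of the main theorem, and counterexamples}\label{consequences}

\begin{proof}[Proof of Theorem~\ref{unique}]
Let $X'$ be as in Theorem~\ref{main}. The group $X$ is simply connected if and only if $(L_X/p)_{W_X}=0$, and center-free if and only if $(L_X/p)^{W_X}=0$ \cite[\S1]{AGMV}. So $X'$ shares either property with $X$. For $p$ odd a simply connected $\Z_p$-reflection group is determined by its rational type \cite[\S1]{Gr}, and a center-free one is the quotient of a simply connected one by its center. Thus $(W_X,L_X)\cong(W_{X'},L_{X'})$ in cases (1) and (2). In case (3) this is Lemma~\ref{rigid}. Now apply \cite[Thm.~1.1]{AGMV}.
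\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Put $G_j=\SU(n)/C_{p^j}$ and $R_j=H^*BG_j$. The spaces $BG_j$ are distinguished by $\pi_2=\Z/p^j$. For $j\geq1$ the group $R_j^2$ is spanned by the class $t_j$ of the central extension $G_{j-1}\to G_j$. The Bockstein of $t_j$ vanishes if and only if $j\ge2$.

For $1\le j<e$ let $Z_j\subseteq G_j$ be the central subgroup of order $p$. Its preimage in $G_{j-1}$ is cyclic, so $t_j$ restricts to a generator $u$ of $H^2BZ_j$. The coaction $R_j\to H^*BZ_j\otimes R_j$ is an injective ring map which sends $t_j$ to $u\otimes1+1\otimes t_j$. As in Duflot's theorem \cite{Du}, it follows that $t_j$ is not a zero divisor.

Let $2\le j\le e-2$. In the Serre spectral sequence of $BZ_j\to BG_j\to BG_{j+1}$, a generator of $H^1BZ_j$ transgresses to $t_{j+1}$, and $u$ survives. Hence
\[
R_j\cong R_{j+1}/(t_{j+1})\otimes\F_p[t_j].
\]
Both factors are closed under Steenrod operations, since the first is the image of $R_{j+1}$ and $t_j$ has trivial Bockstein. In particular $R_j/(t_j)\cong R_{j+1}/(t_{j+1})$. By descending induction $R_j\cong R_{e-1}/(t_{e-1})\otimes H^*BS^1$ as unstable algebras.
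\end{proof}

\begin{proof}[Proof of Theorem~\ref{simple}]
By Theorems~\ref{main} and \ref{unique} we need only compare the algebras $R_j$ for $1\le j\le e-1$. The Bockstein on $R_j^2$ singles out $j=1$. It remains to separate $j=e-1$ from $2\le j\le e-2$, so let $e\ge4$.

The non-trivial maps $\eta\colon R_j\to H^*B\Z/p$ for which $R_j\to\cT_\eta R_j$ is an isomorphism are those coming from $Z_j$. For these the canonical map $R_j\to H^*B\Z/p\otimes\cT_\eta R_j$ is the coaction. So the unstable algebra $R_j$ determines whether the component
\[
\partial\colon R_j\longrightarrow H^1BZ_j\otimes R_j
\]
of the coaction vanishes. For $j\le e-2$ it does, because $Z_j$ lies in a central cyclic group of order $p^2$.

For $j=e-1$ we use $BG_e\simeq B\PU(n)$, for which $H^3(BG_e;\Z_p)=\Z/p^e$ and $H^5(BG_e;\Z_p)=0$ \cite[Thm.~1.1]{Gu}. Lift $t_e$ to a class $\tilde t$ with coefficients in $\Z/p^e$, and let $\chi\ne0$ be the mod $p$ reduction of its integral Bockstein. The integral Bockstein of $\tilde t^{\,2}$ is zero and reduces to $2t_e\chi$, so $t_e\chi=0$.

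Let $a$ generate $H^1BZ_{e-1}$. In the Serre spectral sequence of $BG_{e-1}\to BG_e$, the class $\chi\otimes a$ is then a permanent cycle. The class $\chi$ is not hit, since $u$ survives. The action of $BZ_{e-1}$ is fiberwise, so $\partial$ sends a representative of $\chi\otimes a$ to $\pm a\otimes\chi\neq0$.
\end{proof}

\section{Appendix: Lattices and component groups}\label{appendix}

We use the classification of $\Z_p$-reflection groups in \cite[\S11]{AGMV}. An irreducible reflection group over $\Q_p$ is either a Weyl group or \emph{exotic}, and in the exotic case its reduction mod $p$ is irreducible.

\begin{lemma}\label{lattice}
Let $(W,L)$ be a finite $\Z_p$-reflection group, and let $L'$ be a $\Z_pW$-lattice with $L'/p\cong L/p$. Then $(W,L')$ is a reflection group with the same reflections, and $(W,L'\otimes\Q)\cong(W,L\otimes\Q)$. On factors which are Weyl groups the isomorphism can be taken $W$-linear.
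\end{lemma}

\begin{proof}
The action on $L'$ is faithful. Reflections have order prime to $p$, and the eigenvalues of such elements are determined mod $p$. This proves the first claim. Two reflections lie in the same irreducible factor if and only if they are joined by a chain in which, for neighbors $s,t$, either $st\ne ts$ or $st^{-1}$ is a reflection. So the factors $W_i$ are the same for $L$ and $L'$. Let $U_i$ and $U_i'$ be their two irreducible reflection representations.

Suppose that one of these is that of a Weyl group, with simple reflections $s_k$. The order of $s_ks_l$ is $2$, $3$, $4$ or $6$, and in either representation it determines the product $a_{kl}a_{lk}$ of Cartan numbers. If the order is $2$, both numbers vanish. Since the Dynkin diagram is a tree, we can rescale the coroots so that the two Cartan matrices agree. Thus $U_i\cong U_i'$.

Otherwise both are exotic. They have the same reduction, namely the non-trivial composition factor of $W_i$ on $L/p$. This suffices if $p\nmid|W_i|$. The remaining exotic groups are $G(m,s,n)$ with $n\ge p$, and $G_{12}$, $G_{29}$, $G_{31}$, $G_{34}$ at $p=3,5,5,7$, which have rank less than $p$. For fixed $p$ they are distinguished by their rank, their order and the largest order of a reflection. For $G(m,s,n)$ these numbers are $n$, $n!\,m^n/s$ and $\max(2,m/s)$.
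\end{proof}

\begin{lemma}\label{rigid}
In Lemma~\ref{lattice}, suppose that $W$ has no factor of type $A_{n-1}$ with $p^2\mid n$. Then $(W,L')\cong(W,L)$.
\end{lemma}

\begin{proof}
Let $Q\subseteq L$ be the coroot lattice, which is a product of irreducible simply connected lattices. Let $P\subseteq Q\otimes\Q$ be the lattice on which all roots are integral. Factors with $P=Q$ split off from $L$ and $L'$ and are determined by their rational type, so we discard them. The others have type $A$ or $E_6$, and $pP\subseteq Q$ by hypothesis.

Let $P_1\subseteq P$ and $L_2$ be the projections of $L$ to $Q\otimes\Q$ and $L^W\otimes\Q$, and put $Q_1=L\cap(Q\otimes\Q)$. Then $L$ is the fiber product of $P_1$ and $L_2$ over the $\F_p$-vector space $P_1/Q_1$. Any two surjections from $L_2$ onto this space differ by an automorphism of $L_2$. So $L$ is determined by its rank, $Q_1$ and $P_1$. Moreover
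\[
pQ_1/pQ=\ker(Q/p\to L/p),\qquad P_1/pP=\operatorname{im}(L/p\to P/p).
\]
In each factor all coroots are conjugate, and a coroot spans the $(-1)$-eigenline of its reflection mod $p$. By rescaling each factor we can therefore identify the coroot lattices of $L$ and $L'$, as $W$-modules, so that the two maps $Q\to L/p\cong L'/p$ agree. The formula for a reflection shows that the roots then agree mod $p$, and hence so do the two maps to $P/p$. Thus $Q_1$ and $P_1$ are the same for $L$ and $L'$.
\end{proof}

In the last lemma we use the notation of Construction~\ref{setup}. The group $\pi=\pi(E)$ is a $p$-group \cite[Prop.~A.4]{JMO92}. We identify it with the stabilizer in $W_E$ of a chamber for $W_E^0$.

\begin{lemma}\label{components}
Let $E$ be a proper subgroup of $V$.
\begin{enumerate}
\item $\pi$ has exponent dividing $p$ and nilpotency class at most $2$.
\item $V^w\ne E$ for every $w\in[\pi,\pi]$.
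\item $\pi$ is generated by elements $w$ with $V^w\ne E$, unless $|W_E|=p$ and $E=V^{W_E}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use induction on $\dim G$. The group $\pi$ embeds in the product of the corresponding groups for the simple factors of $G/Z(G)$. So we may take $G$ simple and center-free, and $E\ne1$. If $p\nmid|\pi_1G|$, then $C_G(x)$ is connected for $1\ne x\in E$, and we replace $G$ by $C_G(x)$. If $G=\PU(n)$, then commutators in $\mathrm U(n)$ embed $\pi$ in $\Hom(E,S^1)$.

This leaves $E_6$ at $p=3$. An element of order $9$ in $W$ has characteristic polynomial $X^6+X^3+1$, so it fixes just three points of $T_G$. If $\pi$ contained one, then $E$ would be cyclic and $\pi$ would embed in $\pi_1G=\Z/3$, which is absurd. So $\pi$ has exponent dividing $3$. A Sylow $3$-subgroup of $W$ has order $81$ and exponent $9$. Hence $|\pi|\le27$, and the class is at most $2$.

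(2) and (3). If $W_E^0\ne1$, then $\pi$ fixes the sum of the positive coroots of $W_E^0$. Simple roots take the value $2$ on this sum, so its reduction mod $p$ is not in $E$, and both statements follow. Assume that $W_E^0=1$.

Let $1\ne w\in[\pi,\pi]$, so that $w$ is central of order $p$. Then $\pi$ acts linearly on the non-zero divisible $\Z_p[\zeta]$-module $(1-w)\dT_G$, with $w$ acting as $\zeta$. If $V^w=E$, then $\pi$ fixes its $(1-\zeta)$-torsion, so it acts by matrices congruent to $1$ modulo $1-\zeta$. Commutators are then congruent to $1$ modulo $(1-\zeta)^2$, whereas $w$ is not. This proves (2).

Statement (3) is clear if $|\pi|\le p$. Otherwise every element of $\pi$ lies in a subgroup $A\cong(\Z/p)^2$. As $A$ acts faithfully on $L$, there are two distinct subgroups $A'$ of order $p$ with $L^{A'}\ne L^A$. For these $A$ acts non-trivially on $L^{A'}/p\subseteq V^{A'}$, so $V^{A'}\ne E$. The two subgroups generate $A$.
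\end{proof}

\end{document}
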